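\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\Z}{\mathbb Z}
\newcommand{\FF}{\operatorname{F}}
\newcommand{\FP}{\operatorname{FP}}
\newcommand{\ra}{\rightarrow}
\newcommand{\bo}{\partial}
\newcommand{\tree}{\mathcal T}
\newcommand{\st}{\mathcal S}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{HNN extensions of modules and solvable groups of type $\FF_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{2020 {\em Mathematics Subject Classification}. 20F10; 20F16, 20F65, 20J05}

\begin{abstract}
A finitely presented solvable group can have unsolvable word problem, but a solvable group of type $\FP_\infty$ cannot. We show that no finite level of the hierarchy between these conditions is enough: for every $n$ there is a solvable group of derived length $3$ and type $\FF_n$ with unsolvable word problem, and it can be taken to be torsion-free. The proof rests on two closure properties, one for tensor products and one for a module analog of HNN extensions, that preserve type $\FF_n$ without any decidability hypothesis. We apply the same construction to show that the conjugacy, subgroup membership, and isomorphism problems are also unsolvable for solvable groups of type $\FF_n$, the first two even for linear groups.
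\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A group has type $\FF_n$ if it admits a classifying space with finite $n$-skeleton. Type $\FF_2$ is finite presentability, and type $\FF_n$ implies the homological condition $\FP_n$. For solvable groups the word problem is understood at both ends of this hierarchy. Kharlampovich~\cite{kh} constructed a finitely presented solvable group of derived length $3$ with unsolvable word problem. Baumslag, Gildenhuys and Strebel~\cite{bgs} gave further examples and treated the isomorphism problem, and Kharlampovich, Myasnikov and Sapir~\cite{kms} found residually finite variants whose word problems are solvable but arbitrarily hard. At the other end, Kropholler~\cite{krop} showed that solvable groups of type $\FP_\infty$ are constructible. Such groups are finitely presented and residually finite~\cite{bb}, and so they have solvable word problem.

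This leaves the question of whether some finite $n$ suffices: {\em does every solvable group of type $\FF_n$ have solvable word problem, once $n$ is large enough?} To our knowledge this has been open for every $n \ge 3$. In this paper we show that the answer is no for all $n$, already in derived length $3$.

Without solvability, higher finiteness is known to be no help. Collins and Miller~\cite{cm} found a finite aspherical $2$-complex whose fundamental group has unsolvable word problem. Recently Bartholdi and Mikhailov~\cite{bm} have embedded every finitely presented group in a group of type $\FF_n$, and OpenAI~\cite{oai} in a group of type $\FF_\infty$. These theorems do not provide solvable overgroups, and by Kropholler's theorem the last one cannot. Among solvable groups, Abels and Brown~\cite{ab} gave examples of type $\FF_n$ with infinitely generated center, but these are linear and so have solvable word problem.

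Our construction has a parallel in work of Hermiller and Mart\'inez-P\'erez~\cite{hm}. They prove that stackability, a geometric strengthening of finite presentability, passes to HNN extensions over finitely generated subgroups whether or not membership in those subgroups is decidable. An HNN extension over a Mihailova subgroup is then a stackable group with unsolvable word problem. In the same paper they treat Baumslag's metabelian group~\cite{baum} and the Diestel-Leader groups by letting a stable letter act as multiplication by a polynomial. Mihailova subgroups and non-ascending HNN extensions both involve nonabelian free groups, so neither is available to us. We prove an analogous closure theorem with modules in place of groups. The following property plays the role of stackability.

\begin{definition}\label{def:stable}
Let $k$ be a commutative ring and $H$ a group. A $kH$-module $F$ is {\em $n$-stable} if the semidirect product $F^j \rtimes H$ has type $\FF_n$ for every $j \ge 0$.
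\end{definition}

In Section~\ref{sec:notation} we fix notation. In particular, for each $n$ we define a ring $R$ of rational functions in a variable $x$ over a ring $k$, a metabelian group $\Gamma$, and an $R\Gamma$-module $V$. The group $\Gamma$ fixes a copy of $R$ in $V$ pointwise, and this copy will serve as a counter.

Section~\ref{sec:stable} shows that type $\FF_n$ passes to quotients of $n$-stable modules by suitable submodules.

In Section~\ref{sec:tensor} we prove the first closure property, which is the geometric part of the paper.

\smallskip

\noindent{\bf Theorem~\ref{thm:tensor}.}
{\em If $F$ is an $n$-stable $kH$-module, then $(V \oplus k) \otimes F$ is an $n$-stable $k[\Gamma \times H]$-module.}

\smallskip

In Section~\ref{sec:hnn} we define the HNN extension $U(\alpha,\beta)$ of a pair of module homomorphisms $\alpha,\beta:M' \ra M$, with $x$ acting as the stable letter. We prove the following counterpart of the closure theorem of~\cite[Section~4]{hm}.

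\smallskip

\noindent{\bf Theorem~\ref{thm:hnn}.}
{\em Let $M$ and $M'$ be $kH$-modules that are free over $k$, with $M \oplus M'$ $n$-stable. Let $\alpha,\beta:M' \ra M$ be $kH$-homomorphisms such that $\alpha$ is split injective over $k$. Then $U(\alpha,\beta) \rtimes (\Gamma \times H)$ has type $\FF_n$. If $k$ has characteristic zero, then $U(\alpha,\beta)$ is torsion-free.}

\smallskip

Section~\ref{sec:applications} contains three applications. For the first, we choose $\alpha$ and $\beta$ so that $\beta\alpha^{-1}$ performs one step of a counter machine.

\smallskip

\noindent{\bf Theorem~\ref{thm:wp}.}
{\em For every $n \ge 2$ there is a solvable group of derived length $3$ and type $\FF_n$ with unsolvable word problem. The group can be chosen to be nilpotent-by-abelian, and in addition either torsion-free or, for any given prime $p$, an extension of a $p$-group by a free abelian group.}

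\smallskip

This is sharp in two ways. Derived length $2$ is impossible by Hall's theorems on metabelian groups~\cite{hall}, and $n=\infty$ is impossible by Kropholler's theorem. The other two applications concern the remaining classical decision problems.

\smallskip

\noindent{\bf Theorem~\ref{thm:conj}.}
{\em For every $n \ge 2$ there is a solvable linear group of derived length at most $3$ and type $\FF_n$ that has unsolvable conjugacy problem, and that has a subgroup of type $\FF_n$ with unsolvable membership problem.}

\smallskip

\noindent{\bf Theorem~\ref{thm:iso}.}
{\em For every $n \ge 2$ there is a recursive sequence of finite presentations of solvable groups of derived length $3$ and type $\FF_n$ for which the isomorphism problem is unsolvable.}

\smallskip

Several other ingredients come from earlier work. Kharlampovich~\cite{kh} simulated counter machines in solvable groups, and tested a counter for zero by a relation imposed only on a deep commutator. Producing an infinitely generated fixed submodule from a long chain of commutators is the idea behind the groups of~\cite{ab}. The horocyclic products of trees in Step~IV of the proof of Theorem~\ref{thm:tensor} are those of \AA berg~\cite{aberg}, Bux~\cite{bux}, and Bartholdi, Neuhauser and Woess~\cite{bnw}.

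\section{Notation and background}\label{sec:notation}

We fix an integer $n \ge 2$ for the rest of the paper. A space is $(-1)$-connected if it is nonempty.

\subsection{Finiteness properties}

We use the following standard facts. For (1) see~\cite[Section~7.2]{geo}, for (2) see~\cite{alonso}, and for (3) see~\cite{brown} or~\cite[Theorem~7.3.1]{geo}.

\begin{lemma}\label{lem:standard}
\begin{enumerate}
\item An extension of a group of type $\FF_n$ by a group of type $\FF_n$ has type $\FF_n$.
\item Type $\FF_n$ passes to retracts, and to quotients by finite normal subgroups.
\item Suppose that $G$ acts on an $(n-1)$-connected CW complex with finitely many orbits of cells, and that each cell stabilizer fixes its cell pointwise and has type $\FF_n$. Then $G$ has type $\FF_n$.
\end{enumerate}
\end{lemma}

\subsection{Rings of rational functions}

Throughout the paper the pair $(k,\mu)$ is one of the following:
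\begin{itemize}
\item $k$ is a finite field with at least $n+2$ elements, and $\mu=1$; or
\item $\mu=(n+1)!$ and $k=\Z[1/\mu]$.
\end{itemize}
Unadorned tensor products are over $k$. Let $\langle \mu \rangle \le k^\times$ act on $k$ by multiplication. For every $j$ the group $k^j \rtimes \langle \mu \rangle$ is finite or an ascending HNN extension of $\Z^j$. Hence
\begin{equation}\label{eq:base}
k^j \rtimes \langle \mu \rangle \text{ has type } \FF_n \text{ for all } j \ge 0.
\end{equation}

Choose $c_1,\ldots,c_n \in k$ so that any two entries of the list $0,1,c_1,\ldots,c_n$ differ by a unit. In characteristic zero we take $c_i=i+1$. Let
$$
R:=k\big[x,(x-c_1)^{-1},\ldots,(x-c_n)^{-1}\big],
\qquad
Q:=\langle \mu,\,x-c_1,\ldots,x-c_n \rangle \le R^\times .
$$
The group $Q$ is free abelian. By partial fractions, the elements $x^j$ with $j \ge 0$ and $(x-c_i)^{-j}$ with $j \ge 1$ form a $k$-basis of $R$. Expansion at $0$ embeds $R$ in $k[[x]]$, and $R=xR \oplus k$. Evaluation at $x=1$ is a ring homomorphism $R \ra k$, and so $1-x$ is not a unit of $R$.

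Let $S:=\{\infty,c_1,\ldots,c_n\}$, and for $s \in S$ let $\nu_s(f)$ be the order of vanishing of $f$ at $s$. The homomorphism $(\nu_s)_{s \in S}:Q \ra \Z^S$ has kernel $\langle \mu \rangle$, and its image consists of the vectors with coordinate sum $0$. For $\ell \in \Z$ put
$$
R_{s,\ell}:=\{f \in R \mid \nu_s(f) \ge -\ell\}.
$$
The submodule $R_{s,0}$ is spanned by part of the basis above, and $R_{s,\ell}=qR_{s,0}$ for a suitable $q \in Q$. Thus each $R_{s,\ell}$ is a $k$-direct summand of $R$.

\begin{lemma}\label{lem:approx}
Let $F$ be a $k$-module, and let $(\ell_s)_{s \in S}$ be integers with $\sum_s \ell_s \ge 0$. Then the map
$$
R \otimes F \longrightarrow \prod_{s \in S} (R \otimes F)/(R_{s,\ell_s} \otimes F)
$$
is surjective, and its kernel is $R' \otimes F$ for a summand $R'$ of $R$ that is free of finite rank over $k$.
\end{lemma}

\begin{proof}
After multiplying by an element of $Q$, we may assume that $\ell_{c_i}=0$ for all $i$ and $\ell_\infty=\ell \ge 0$. The submodule $R_{c_i,0}$ is spanned by the basis elements other than the $(x-c_i)^{-j}$. The submodule $R_{\infty,\ell}$ is spanned by those other than the $x^j$ with $j>\ell$. The $n+1$ omitted sets are pairwise disjoint, and the basis elements lying in none of them are $1,x,\ldots,x^\ell$. Both claims follow.
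\end{proof}

\subsection{The group $\Gamma$ and the module $V$}

Let $\Delta:=R \rtimes Q$, with $Q$ acting by multiplication. For finite $k$ this is a Diestel-Leader group~\cite{bnw}. In characteristic zero, groups of this form are studied by Kropholler and Mullaney~\cite{km}.

Let $W$ be the free $R$-module with basis $u,w$. The group $\Delta$ acts $R$-linearly on $W$, fixing $w$, by
$$
a \cdot u=u+aw \quad (a \in R), \qquad q \cdot u=q^{-1}u \quad (q \in Q).
$$
For $b \in R$ let $L_b:=R(u+bw)$. Then $a \cdot L_b=L_{a+b}$ and $q \cdot L_b=L_{qb}$. Each $L_b$ is a complement to $Rw$, and $W=L_0 \oplus L_1$.

\begin{notation}\label{not:V}
Let $\Gamma:=\Delta^n$ and $V:=W \otimes_R \cdots \otimes_R W$ with $n$ factors, where the $i$-th copy of $\Delta$ acts on the $i$-th factor. For $J \subseteq \{1,\ldots,n\}$ let $v_J$ be the tensor with $u$ in the positions belonging to $J$ and $w$ in the other positions. The $v_J$ form an $R$-basis of $V$. We write $e:=v_\emptyset$.
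\end{notation}

The group $\Gamma$ is metabelian. It commutes with multiplication by $x$ on $V$, and it fixes $Re$ pointwise. We regard $k$ as a trivial $\Gamma$-module.

\subsection{Counter machines}

A {\em two-counter machine} has a finite set $\Theta$ of states. Each state $\theta$ carries one instruction, of one of the following kinds, where $i \in \{1,2\}$:
\begin{itemize}
\item[(Inc$_i$)] add $1$ to counter $i$ and go to state $\theta'$;
\item[(Test$_i$)] if counter $i$ is $0$ go to state $\theta'$, and otherwise subtract $1$ from it and go to state $\theta''$;
\item[(Halt)] stop.
\end{itemize}
A {\em configuration} is a triple $\kappa=(\theta,j_1,j_2)$ with $\theta \in \Theta$ and integers $j_1,j_2 \ge 0$. If $\theta$ is not a Halt state, then $\kappa$ has a unique successor $\kappa^+$. We say that $\kappa$ {\em halts} if repeatedly taking successors leads to a Halt state. Minsky~\cite{minsky} showed that there is a two-counter machine whose set of halting configurations is not recursive.

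\section{The $n$-stable property}\label{sec:stable}

Finite direct powers of an $n$-stable module are $n$-stable by definition. Direct summands of an $n$-stable module are $n$-stable by Lemma~\ref{lem:standard}(2). In this section we obtain a result on quotients, using a descent argument based on Milnor's join construction.

For an epimorphism $\pi:\widetilde G \ra G$ and $r \ge 1$, the {\em $r$-th fiber power} is
$$
\widetilde G_r:=\{(g_1,\ldots,g_r) \in \widetilde G^r \mid \pi(g_1)=\cdots=\pi(g_r)\}.
$$

\begin{proposition}\label{prop:fiber}
If $\widetilde G_r$ has type $\FF_n$ for every $r \ge 1$, then $G$ has type $\FF_n$.
\end{proposition}

\begin{proof}
Call a space {\em small} if it is homotopy equivalent to a CW complex with finite $n$-skeleton. A homotopy pushout of small spaces is small, as one sees by forming the double mapping cylinder of cellular maps between such complexes.

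Let $X$ be a contractible free $\widetilde G$-complex, and let $Y:=X/\ker \pi$. Then $G$ acts freely on $Y$. For the diagonal action we have $Y^r/G=X^r/\widetilde G_r$, and so $Y^r/G$ is small for all $r \ge 1$.

Let $Y^{*t}$ be the join of $t$ copies of $Y$. We show by induction on $t$ that $(Y^{*t} \times Y^r)/G$ is small for all $r \ge 0$. The case $t=1$ was just proved. The space $(Y^{*(t+1)} \times Y^r)/G$ is the homotopy pushout of the projections
$$
(Y^{*t} \times Y^r)/G \longleftarrow (Y^{*t} \times Y^{r+1})/G \longrightarrow Y^{r+1}/G,
$$
which gives the inductive step.

The join $Y^{*(n+1)}$ is $(n-1)$-connected, and $G$ acts freely on it with small quotient. Hence there is a CW complex with finite $n$-skeleton, fundamental group $G$, and $(n-1)$-connected universal cover. Attaching cells of dimension greater than $n$ turns it into a classifying space for $G$.
\end{proof}

\begin{corollary}\label{cor:coker}
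Let $\bo:U_1 \ra U_0$ be an injective homomorphism of $kH$-modules. If $U_0 \oplus U_1$ is $n$-stable, then $(U_0/\bo U_1) \rtimes H$ has type $\FF_n$.
\end{corollary}

\begin{proof}
Consider the epimorphism $U_0 \rtimes H \ra (U_0/\bo U_1) \rtimes H$. Since $\bo$ is injective, its $r$-th fiber power is isomorphic to $(U_0 \oplus U_1^{r-1}) \rtimes H$. This group is a retract of $(U_0 \oplus U_1)^r \rtimes H$, and so it has type $\FF_n$. Now apply Proposition~\ref{prop:fiber}.
\end{proof}

\section{Tensor products and stability}\label{sec:tensor}

The fixed submodule $Re$ of $V$ is not finitely generated, so $V$ cannot be handled one layer at a time. Instead we build a complex in which each of the $n$ tensor factors of $V$ contributes one degree of connectivity, and whose cell stabilizers meet $V$ only in submodules that avoid $Re$.

\begin{theorem}\label{thm:tensor}
If $F$ is an $n$-stable $kH$-module, then $(V \oplus k) \otimes F$ is an $n$-stable $k[\Gamma \times H]$-module.
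\end{theorem}

\begin{proof}
\noindent{\it Step I. A reduction:}

\smallskip

Given $j \ge 0$, let $H':=F^j \rtimes H$, and let $H'$ act on $F^j$ through its quotient $H$. Then $(F^j)^i \rtimes H' \cong F^{ij+j} \rtimes H$, and so $F^j$ is an $n$-stable $kH'$-module. Moreover
$$
\big((V \oplus k) \otimes F\big)^j \rtimes (\Gamma \times H) \cong (V \otimes F^j) \rtimes (\Gamma \times H').
$$
Hence it suffices to prove, for every $H$ and every $n$-stable $kH$-module $F$, that
$$
G:=(V \otimes F) \rtimes (\Gamma \times H)
$$
has type $\FF_n$.

\bigskip

\noindent{\it Step II. A cube complex:}

\smallskip

Let $\st$ be the star-shaped tree with a center vertex and one leaf for each line $L_b$, $b \in R$. The group $\Delta$ acts on $\st$, fixing the center and permuting the leaves transitively. The leaf $L_0$ and its edge both have stabilizer $Q$.

Let $\Lambda$ be an $R$-module, let $r \ge 0$, and put
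$$
N:=W \otimes_R \cdots \otimes_R W \otimes_R \Lambda,
$$
with $r$ factors $W$. For a cell $\sigma=\sigma_1 \times \cdots \times \sigma_r$ of $\st^r$, define a submodule $N_\sigma \le N$ as follows. For each $i$ such that $\sigma_i$ is a leaf $L_b$, take the submodule obtained by replacing the $i$-th factor $W$ with $L_b$. Then $N_\sigma$ is the sum of these submodules. If $\tau$ is a face of $\sigma$, then $N_\sigma \le N_\tau$.

Give $N$ the discrete topology, and define
$$
E_r(\Lambda):=(N \times \st^r)/\!\sim,
$$
where $(m,y) \sim (m',y)$ whenever $y$ lies in the open cell $\sigma$ and $m-m' \in N_\sigma$. This is a cube complex with one cell for each pair $(m+N_\sigma,\sigma)$. We take $(0,\text{center},\ldots,\text{center})$ as basepoint. Then $E_r$ is a functor from $R$-modules to based complexes, and $E_r(0)=\st^r$ is contractible.

\bigskip

\noindent{\it Step III. The complex $E_r(\Lambda)$ is $(r-1)$-connected:}

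\smallskip

We use induction on $r$, for all $\Lambda$ at once. The space $E_0(\Lambda)$ is the nonempty set $\Lambda$. Let $r \ge 1$, and put
$$
Y:=E_{r-1}(W \otimes_R \Lambda), \qquad Y_b:=E_{r-1}\big((W/L_b) \otimes_R \Lambda\big).
$$
These spaces are $(r-2)$-connected by induction. Let $p_b:Y \ra Y_b$ be induced by the quotient map. Projecting to the last coordinate of $\st^r$ shows that $E_r(\Lambda)$ is the union of the mapping cylinders of all the $p_b$, glued along $Y$.

First consider the union $D$ of the mapping cylinders of $p_0$ and $p_1$. If $r=1$, then $(p_0,p_1):Y \ra Y_0 \times Y_1$ is a bijection because $W=L_0 \oplus L_1$. So $D$ is a complete bipartite graph, and is connected.

Now let $r \ge 2$. The isomorphism $W/L_0 \cong L_1 \le W$ induces a section $Y_0 \ra Y$ of $p_0$. Its composite with $p_1$ is induced by the zero homomorphism, and therefore factors through the contractible space $E_{r-1}(0)$. The same holds with $0$ and $1$ interchanged. It follows that
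$$
\pi_j(Y) \longrightarrow \pi_j(Y_0) \times \pi_j(Y_1)
\quad\text{and}\quad
H_j(Y) \longrightarrow H_j(Y_0) \oplus H_j(Y_1)
$$
are surjective for all $j \ge 1$. By van Kampen's theorem $D$ is simply connected. Since $\widetilde H_{j-1}(Y)=0$ for $j \le r-1$, the Mayer-Vietoris sequence gives $H_j(D)=0$ for $1 \le j \le r-1$. By the Hurewicz theorem $D$ is $(r-1)$-connected.

Finally, for any $r \ge 1$, each map $p_b$ has a section, since $W=L_b \oplus Rw$. So $p_b$ is a map between $(r-2)$-connected spaces that is surjective on $\pi_{r-1}$, and its mapping cylinder is $(r-1)$-connected relative to $Y$. Attaching the remaining cylinders to $D$ therefore preserves $(r-1)$-connectedness. This completes the induction.

\bigskip

\noindent{\it Step IV. The cell stabilizers:}

\smallskip

Take $r=n$ and $\Lambda=R \otimes F$, so that $N=V \otimes F$. The group $G$ acts on $E_n(\Lambda)$: the subgroup $N$ acts by translations, $\Gamma$ acts on both $N$ and $\st^n$, and $H$ acts on $N$. Cell stabilizers fix their cells pointwise. Every cell is in the orbit of a cell $(N_\sigma,\sigma)$ in which each $\sigma_i$ is the center, the leaf $L_0$, or the edge joining them. In particular there are finitely many orbits. By Step~III and Lemma~\ref{lem:standard}(3), it remains to show that the stabilizer $G_\sigma$ of such a cell has type $\FF_n$.

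Let $I$ be the set of indices for which $\sigma_i$ is the center, and let $K$ be the set for which $\sigma_i$ is the leaf. Then $I \cap K=\emptyset$, and
$$
N_\sigma=\bigoplus_{J \cap K \neq \emptyset} Rv_J \otimes F,
\qquad
G_\sigma=P \rtimes (Q^n \times H),
\quad\text{where } P:=N_\sigma \rtimes R^I .
$$
From now on $J$ ranges over the sets that meet $K$.

Define an embedding $\lambda:Q \ra Q^n$ by giving $\lambda(q)$ the coordinate $q^{-n}$ in the positions of $K$, and the coordinate $q$ elsewhere. Then $\lambda(q)$ acts on $R^I$ as multiplication by $q$. It acts on $Rv_J \otimes F$ as multiplication by $q^{d_J}$, where
$$
d_J:=n\,|J \cap K|-|J \smallsetminus K| \ \ge\ n-(n-1)=1 .
$$
The subgroup $G':=P \rtimes (\lambda(Q) \times H)$ is normal in $G_\sigma$, with finitely generated abelian quotient. By Lemma~\ref{lem:standard}(1) it suffices to show that $G'$ has type $\FF_n$.

For $s \in S$ and $\ell \in \Z$ define
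$$
P_{s,\ell}:=\Big(\bigoplus_J R_{s,d_J\ell}\,v_J \otimes F\Big) \rtimes (R_{s,\ell})^I .
$$
This is a subgroup of $P$. Indeed, an element $a$ of the $i$-th copy of $R$, with $i \in I$, fixes $v_J$ if $i \notin J$. If $i \in J$, it sends $v_J$ to $v_J+av_{J \smallsetminus \{i\}}$, and $d_{J \smallsetminus \{i\}}=d_J+1$. Since every $d_J$ is positive, the subgroups $P_{s,\ell}$ increase with $\ell$ and have union $P$. They are normalized by $H$, and $\lambda(q)$ conjugates $P_{s,\ell}$ to $P_{s,\ell-\nu_s(q)}$.

Let $\tree_s$ be the graph with vertices $(\ell,gP_{s,\ell})$, for $\ell \in \Z$ and $g \in P$, in which $(\ell,gP_{s,\ell})$ is joined to $(\ell+1,gP_{s,\ell+1})$. Call $\ell$ the {\em height} of the vertex. The graph is connected, and each vertex has exactly one neighbor above it and at least one below it. So $\tree_s$ is a tree, possibly of infinite valence. The group $G'$ acts on $\tree_s$, with $P$ acting by left multiplication and $\lambda(Q) \times H$ by conjugation. The element $\lambda(q)$ shifts heights by $-\nu_s(q)$.

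Let $X:=\prod_{s \in S}\tree_s$, and let $h:X \ra \mathbb R$ be the sum of the heights. Since $\sum_s \nu_s(q)=0$ for $q \in Q$, the function $h$ is $G'$-invariant. Let $Z:=h^{-1}(n+1)$, with the cell structure given by slicing the cubes of $X$.

At each vertex of $X$ the ascending link for $h$ is a simplex, and the descending link is a join of $n+1$ nonempty discrete sets. Both are $(n-1)$-connected. By the Morse lemma of Bestvina and Brady~\cite[Lemma~2.5]{bbr}, the space $X$ is obtained from $Z$, up to homotopy, by successively coning off such links. Hence the pair $(X,Z)$ is $n$-connected. As $X$ is contractible, $Z$ is $(n-1)$-connected.

A cube of $X$ is determined by its lowest vertex and by the set of factors in which it is an edge. So the stabilizer of a cube is the stabilizer of its lowest vertex, and it fixes the cube pointwise. If the cube meets $Z$, then the heights $(\ell_s)$ of the lowest vertex satisfy $0 \le \sum_s \ell_s \le n+1$. Modulo $\lambda(Q)$ there are only finitely many such height vectors.

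Fix one of them. We claim that $P$ acts transitively on $\prod_s P/P_{s,\ell_s}$. Given a tuple of cosets, apply Lemma~\ref{lem:approx} in each coordinate of $R^I$. This gives an element of $R^I$ that carries the tuple to one of the form $(m_sP_{s,\ell_s})_s$ with all $m_s \in N_\sigma$. Next apply the lemma in each summand $Rv_J \otimes F$, with the integers $d_J\ell_s$. This gives an element of $N_\sigma$ that carries the new tuple to $(P_{s,\ell_s})_s$. The claim follows, and so $G'$ has finitely many orbits of cells in $Z$.

The stabilizer in $G'$ of the vertex $(\ell_s,P_{s,\ell_s})_s$ is
$$
\Big(\bigcap_s P_{s,\ell_s}\Big) \rtimes \big(\langle \lambda(\mu) \rangle \times H\big).
$$
By Lemma~\ref{lem:approx}, the intersection has the form $N' \rtimes B'$, where $N' \cong F^j$ as a $kH$-module and $B' \cong k^{j'}$ for some finite $j$ and $j'$. The subgroup $N' \rtimes H \cong F^j \rtimes H$ is normal in the stabilizer, and has type $\FF_n$ because $F$ is $n$-stable. The quotient is $k^{j'} \rtimes \langle \mu \rangle$, which has type $\FF_n$ by~\eqref{eq:base}. Thus every cell stabilizer in $Z$ has type $\FF_n$. Lemma~\ref{lem:standard}(3) now shows that $G'$ has type $\FF_n$, as required.
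\end{proof}

\section{HNN extensions of modules}\label{sec:hnn}

Consider an HNN extension of groups given by two embeddings $\alpha$ and $\beta$, with stable letter $t$. The homology of its infinite cyclic cover is computed from the map $1 \otimes \alpha-t \otimes \beta$ of $\Z[t^{\pm 1}]$-modules. We take the cokernel of such a map as our definition, with $V$ in place of $\Z[t^{\pm 1}]$.

\begin{definition}\label{def:hnn}
Let $\alpha,\beta:M' \ra M$ be homomorphisms of $kH$-modules. Their {\em HNN extension} $U(\alpha,\beta)$ is the cokernel of the $k[\Gamma \times H]$-homomorphism
$$
\bo:=1 \otimes \alpha-x \otimes \beta:\ V \otimes M' \longrightarrow V \otimes M .
$$
\end{definition}

Suppose that $M$ and $M'$ are free over $k$. Using the basis $v_J$, the map $\bo$ is a direct sum, over $k$, of $2^n$ copies of a map $R \otimes M' \ra R \otimes M$. Expansion at $x=0$ embeds these two modules in $M'[[x]]$ and $M[[x]]$. In these terms the map is
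\begin{equation}\label{eq:series}
\sum_{i \ge 0} m_ix^i \ \longmapsto\ \alpha(m_0)+\sum_{i \ge 0}\big(\alpha(m_{i+1})-\beta(m_i)\big)x^{i+1}.
\end{equation}

\begin{theorem}\label{thm:hnn}
Let $M$ and $M'$ be $kH$-modules that are free over $k$, with $M \oplus M'$ $n$-stable. Let $\alpha,\beta:M' \ra M$ be $kH$-homomorphisms such that $\alpha$ is split injective over $k$. Then $U(\alpha,\beta) \rtimes (\Gamma \times H)$ has type $\FF_n$. If $k$ has characteristic zero, then $U(\alpha,\beta)$ is torsion-free.
\end{theorem}

\begin{proof}
If $m_i$ is the first nonzero coefficient of a series, then by~\eqref{eq:series} the coefficient of $x^i$ in its image is $\alpha(m_i) \neq 0$. Hence $\bo$ is injective. The module $(V \otimes M) \oplus (V \otimes M')$ is a direct summand of $(V \oplus k) \otimes (M \oplus M')$, and so it is $n$-stable by Theorem~\ref{thm:tensor}. The first claim now follows from Corollary~\ref{cor:coker}.

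Let $k=\Z[1/\mu]$. Primes dividing $\mu$ act invertibly on $U(\alpha,\beta)$, so consider a prime $p \nmid \mu$. The map $\alpha$ remains injective modulo $p$, and $R/pR$ embeds in $(\Z/p)[[x]]$. The argument above therefore shows that $\bo$ is injective modulo $p$. If $py=\bo z$, then $z=pz'$ for some $z'$. Since $V \otimes M$ is torsion-free, $y=\bo z'$. Thus $U(\alpha,\beta)$ has no $p$-torsion.
\end{proof}

The next lemma takes the place of Britton's lemma. It relates vanishing in $U(\alpha,\beta)$ to iteration of the partial map $\beta\alpha^{-1}$.

\begin{lemma}\label{lem:britton}
Suppose that $M$ and $M'$ are free over $k$, and let $m \in M$.
\begin{enumerate}
\item If there are $m_0,\ldots,m_r \in M'$ with $\alpha(m_0)=m$, with $\alpha(m_{i+1})=\beta(m_i)$ for $i<r$, and with $\beta(m_r)=0$, then $e \otimes m$ is in the image of $\bo$.
\item If $e \otimes m$ is in the image of $\bo$, then there are $m_0,m_1,\ldots \in M'$ with $\alpha(m_0)=m$ and $\alpha(m_{i+1})=\beta(m_i)$ for all $i$, such that $\sum_i \phi(m_i)x^i \in R$ for every $k$-linear map $\phi:M' \ra k$.
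\end{enumerate}
\end{lemma}

\begin{proof}
For (1), we have $e \otimes m=\bo\big(\sum_i x^ie \otimes m_i\big)$.

For (2), let $z \in R \otimes M'$ be the $e$-coordinate of a preimage of $e \otimes m$, and let $\sum_i m_ix^i$ be its expansion. The equations on the $m_i$ follow from~\eqref{eq:series}. The series $\sum_i \phi(m_i)x^i$ is the expansion of $(1 \otimes \phi)(z) \in R$.
\end{proof}

\section{Applications and decision problems}\label{sec:applications}

Fix a two-counter machine, with state set $\Theta$, whose set of halting configurations is not recursive. We begin by encoding it in a pair of module homomorphisms.

By~\eqref{eq:base}, $k$ is an $n$-stable module over $\langle \mu \rangle$. Applying Theorem~\ref{thm:tensor} twice shows that $(V \oplus k) \otimes (V \oplus k)$ is $n$-stable over
$$
H:=\Gamma \times \Gamma \times \langle \mu \rangle .
$$
Here each copy of $\Gamma$ acts on its own tensor factor, and $\mu$ acts as a scalar.

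Let $M:=\bigoplus_{\theta \in \Theta}(V \otimes V)$, and write $y_\theta$ for the copy of $y \in V \otimes V$ in the summand indexed by $\theta$. Let $M':=\bigoplus_{\theta \in \Theta}M'_\theta$. The summand $M'_\theta$, and the maps $\alpha,\beta:M' \ra M$ on it, are defined as follows, where $v,v' \in V$ and $c \in k$.

\medskip

\noindent{\em Case 1: The instruction of $\theta$ is {\rm Halt}.}
Let $M'_\theta:=V \otimes V$, with $\alpha(y):=y_\theta$ and $\beta(y):=0$.

\medskip

\noindent{\em Case 2: The instruction of $\theta$ is {\rm Inc$_1$}.}
Let $M'_\theta:=V \otimes V$, with
$$
\alpha(v \otimes v'):=(v \otimes v')_\theta, \qquad \beta(v \otimes v'):=(xv \otimes v')_{\theta'} .
$$

\noindent{\em Case 3: The instruction of $\theta$ is {\rm Test$_1$}.}
Let $M'_\theta:=(V \oplus k) \otimes V$, with
\begin{align*}
\alpha\big((v,c) \otimes v'\big)&:=\big((xv+ce) \otimes v'\big)_\theta,\\
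\beta\big((v,c) \otimes v'\big)&:=(ce \otimes v')_{\theta'}+(v \otimes v')_{\theta''} .
\end{align*}

\medskip

For Inc$_2$ and Test$_2$, interchange the two tensor factors.

The maps $\alpha$ and $\beta$ are $kH$-homomorphisms, because $\Gamma$ commutes with $x$ and fixes $e$. Since $R=xR \oplus k$, the map $(v,c) \mapsto xv+ce$ is split injective over $k$, and hence so is $\alpha$. The modules $M$ and $M'$ are free over $k$. Their sum is a direct summand of a finite power of $(V \oplus k) \otimes (V \oplus k)$, and so it is $n$-stable. Thus the hypotheses of Theorem~\ref{thm:hnn} hold.

\begin{notation}\label{not:G}
Let $\widehat H:=\Gamma \times H$, a metabelian group. Let $U_0:=V \otimes M$ and $U_1:=V \otimes M'$, and let $U:=U(\alpha,\beta)=U_0/\bo U_1$. Put $G:=U \rtimes \widehat H$. For a configuration $\kappa=(\theta,j_1,j_2)$ let
$$
[\kappa]:=(x^{j_1}e \otimes x^{j_2}e)_\theta \in M, \qquad z_\kappa:=e \otimes [\kappa] \in U_0 .
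$$
\end{notation}

By Theorem~\ref{thm:tensor}, the module $U_0 \oplus U_1$ is $n$-stable over $\widehat H$. In particular $U_0 \rtimes \widehat H$ is finitely generated. Its elements are finite arrays of rational functions, for which products and equality are computable. So, given $\kappa$, we can find a word in a fixed finite generating set that represents $z_\kappa$, by enumerating words.

\begin{proposition}\label{prop:halting}
The element $z_\kappa$ lies in $\bo U_1$ if and only if $\kappa$ halts.
\end{proposition}

\begin{proof}
For each configuration $\kappa$ there is a unique $\widetilde\kappa \in M'$ with $\alpha(\widetilde\kappa)=[\kappa]$. For a Test$_1$ state it is $(x^{j_1-1}e,0) \otimes x^{j_2}e$ if $j_1>0$, and $(0,1) \otimes x^{j_2}e$ if $j_1=0$. Test$_2$ states are symmetric, and for the other states it is $x^{j_1}e \otimes x^{j_2}e$. By the definition of $\beta$, we have $\beta(\widetilde\kappa)=0$ if $\kappa$ is in a Halt state, and $\beta(\widetilde\kappa)=[\kappa^+]$ otherwise.

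Let $\kappa=\kappa_0,\kappa_1,\ldots$ be the computation starting at $\kappa$. If it halts, then Lemma~\ref{lem:britton}(1), applied with $m_i=\widetilde\kappa_i$, shows that $z_\kappa \in \bo U_1$.

Suppose instead that the computation is infinite and that $z_\kappa \in \bo U_1$. Let $m_0,m_1,\ldots$ be given by Lemma~\ref{lem:britton}(2). Since $\alpha$ is injective, induction gives $m_i=\widetilde\kappa_i$ for all $i$. Define $\varepsilon:M \ra k$ by taking the coefficient of $e \otimes e$ in each summand, which lies in $R \otimes R$, evaluating both variables at $1$, and summing over $\Theta$. Then $\varepsilon([\kappa_i])=1$ for all $i$. Taking $\phi=\varepsilon\alpha$ in the lemma shows that $\sum_i x^i \in R$. This is a contradiction, because $1-x$ is not a unit of $R$.
\end{proof}

\subsection{The word problem}

\begin{theorem}\label{thm:wp}
For every $n \ge 2$ there is a solvable group of derived length $3$ and type $\FF_n$ with unsolvable word problem. The group can be chosen to be nilpotent-by-abelian, and in addition either torsion-free or, for any given prime $p$, an extension of a $p$-group by a free abelian group.
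\end{theorem}

\begin{proof}
The group $G$ of Notation~\ref{not:G} has type $\FF_n$ by Theorem~\ref{thm:hnn}. From $\kappa$ we can compute a word representing the image of $z_\kappa$ in $G$. By Proposition~\ref{prop:halting}, this word is trivial if and only if $\kappa$ halts. Hence the word problem of $G$ is unsolvable.

Since $U$ is abelian and $\widehat H$ is metabelian, $G$ has derived length at most $3$. Finitely generated metabelian groups are residually finite~\cite{hall}, so finitely presented ones have solvable word problem. Thus the derived length is exactly $3$.

The normal subgroup $U \rtimes R^{3n}$ of $G$ has free abelian quotient $Q^{3n} \times \langle \mu \rangle$. For $a \in R^{3n}$, the operator $a-1$ on $U_0$ lowers the total number of factors $u$ in a basis tensor. So $R^{3n}$ acts nilpotently on $U_0$ and on $U$, and $U \rtimes R^{3n}$ is nilpotent. If $k$ is finite of characteristic $p$, this subgroup is a $p$-group. If $k=\Z[1/\mu]$, then $\widehat H$ is torsion-free, and $U$ is torsion-free by Theorem~\ref{thm:hnn}. In that case $G$ is torsion-free.
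\end{proof}

A finitely presented group whose Dehn function has a recursive upper bound has solvable word problem. This gives the following.

\begin{corollary}\label{cor:dehn}
For every $n \ge 2$ there is a solvable group of type $\FF_n$ whose Dehn function has no recursive upper bound.
\end{corollary}

\begin{remark}
When $k$ is finite, the group $\Delta$ is not of type $\FP_{n+1}$ (see~\cite{bux,bnw}). Since $\Delta$ is a retract of $G$, in this case $G$ has type $\FF_n$ but not type $\FP_{n+1}$.
\end{remark}

\subsection{The conjugacy and membership problems}

For the second application we use the map $\bo$ to define an automorphism, instead of passing to its cokernel.

\begin{theorem}\label{thm:conj}
For every $n \ge 2$ there is a solvable linear group of derived length at most $3$ and type $\FF_n$ that has unsolvable conjugacy problem, and that has a subgroup of type $\FF_n$ with unsolvable membership problem.
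\end{theorem}

\begin{proof}
Let $\langle t \rangle$ be an infinite cyclic group acting on $U_0 \oplus U_1$ by $t(y,z):=(y+\bo z,z)$. This action commutes with that of $\widehat H$, so we can form
$$
\widehat G:=(U_0 \oplus U_1) \rtimes (\widehat H \times \langle t \rangle).
$$
This group has derived length at most $3$. It has type $\FF_n$ by Lemma~\ref{lem:standard}(1), because $U_0 \oplus U_1$ is $n$-stable over $\widehat H$.

Since $t$ is central in $\widehat H \times \langle t \rangle$, its conjugates in $\widehat G$ are the elements $yt$ with $y \in (1-t)(U_0 \oplus U_1)=\bo U_1$. By Proposition~\ref{prop:halting}, $z_\kappa t$ is conjugate to $t$ if and only if $\kappa$ halts. The subgroup $\bo U_1 \rtimes \widehat H$ is isomorphic to $U_1 \rtimes \widehat H$, and so has type $\FF_n$. It contains $z_\kappa$ if and only if $\kappa$ halts. Thus both problems are unsolvable.

It remains to show that $\widehat G$ is linear. In the definition of $M'$, enlarge each summand $k$ to a copy of $V$ by means of $c \mapsto ce$. Extend $\alpha$ and $\beta$ by the same formulas, with $ce$ replaced by an arbitrary element of $V$. This embeds $U_0 \oplus U_1$ equivariantly in a free module of finite rank over the domain $R \otimes R \otimes R$, on which $\widehat H \times \langle t \rangle$ acts linearly. Hence there is a representation of $\widehat G$ by affine maps over the fraction field of this domain that is faithful on $U_0 \oplus U_1$. The quotient $\widehat H \times \langle t \rangle$ is a finite product of copies of $\Delta \le \operatorname{GL}_2(R)$ and of $\Z$, so it has a faithful representation over the same field. The direct sum of the two representations is faithful on $\widehat G$.
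\end{proof}

\subsection{The isomorphism problem}

As in~\cite{bgs}, the isomorphism problem is reached through central elements whose triviality cannot be decided.

\begin{theorem}\label{thm:iso}
For every $n \ge 2$ there is a recursive sequence of finite presentations of solvable groups of derived length $3$ and type $\FF_n$ for which the isomorphism problem is unsolvable.
\end{theorem}

\begin{proof}
Take $k$ finite of characteristic $p$, so that $\mu=1$ and $\widehat H=\Delta^{3n}$. The group $\Delta$ has trivial center. Hence the center of $G$ lies in $U$, and all of its elements have order dividing $p$. The image $\bar z_\kappa$ of $z_\kappa$ in $G$ is central, because $\Gamma$ fixes $Re$ pointwise.

Let $\langle g \rangle$ be cyclic of order $p^2$, and put
$$
G_\kappa:=(G \times \langle g \rangle)/\langle \bar z_\kappa\, g^{-p} \rangle .
$$
The subgroup being factored out is central of order $p$ and meets $G$ trivially. So $G_\kappa$ has derived length $3$, and it has type $\FF_n$ by Lemma~\ref{lem:standard}. A finite presentation of $G_\kappa$ can be computed from $\kappa$ and a fixed finite presentation of $G$.

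If $\kappa$ halts, then $\bar z_\kappa$ is trivial and $G_\kappa \cong G \times \Z/p$. This group has no central element of order $p^2$. If $\kappa$ does not halt, then $\langle \bar z_\kappa g^{-p} \rangle$ meets $\langle g \rangle$ trivially, and so the image of $g$ is central of order $p^2$. Fixing one halting configuration $\kappa_*$, we conclude that $G_\kappa \cong G_{\kappa_*}$ if and only if $\kappa$ halts.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ab}
Abels, H. and Brown, K.S.,
{\em Finiteness properties of solvable $S$-arithmetic groups: an example},
J.~Pure Appl.~Algebra {\bf 44} (1987), 77--83.

\bibitem{aberg}
\AA berg, H.,
{\em Bieri-Strebel valuations (of finite rank)},
Proc.~London Math.~Soc.~(3) {\bf 52} (1986), 269--304.

\bibitem{alonso}
Alonso, J.M.,
{\em Finiteness conditions on groups and quasi-isometries},
J.~Pure Appl.~Algebra {\bf 95} (1994), 121--129.

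\bibitem{bm}
Bartholdi, L. and Mikhailov, R.,
{\em Every countable group embeds in a group of type $\FP_n$},
arXiv:2609.37562.

\bibitem{bnw}
Bartholdi, L., Neuhauser, M., and Woess, W.,
{\em Horocyclic products of trees},
J.~Eur.~Math.~Soc.~{\bf 10} (2008), 771--816.

\bibitem{baum}
Baumslag, G.,
{\em A finitely presented metabelian group with a free abelian derived group of infinite rank},
Proc.~Amer.~Math.~Soc.~{\bf 35} (1972), 61--62.

\bibitem{bb}
Baumslag, G. and Bieri, R.,
{\em Constructable solvable groups},
Math.~Z.~{\bf 151} (1976), 249--257.

\bibitem{bgs}
Baumslag, G., Gildenhuys, D., and Strebel, R.,
{\em Algorithmically insoluble problems about finitely presented solvable groups, Lie and associative algebras},
I, J.~Pure Appl.~Algebra {\bf 39} (1986), 53--94; II, J.~Algebra {\bf 97} (1985), 278--285.

\bibitem{bbr}
Bestvina, M. and Brady, N.,
{\em Morse theory and finiteness properties of groups},
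Invent.~Math.~{\bf 129} (1997), 445--470.

\bibitem{brown}
Brown, K.S.,
{\em Finiteness properties of groups},
J.~Pure Appl.~Algebra {\bf 44} (1987), 45--75.

\bibitem{bux}
Bux, K.-U.,
{\em Finiteness properties of certain metabelian arithmetic groups in the function field case},
Proc.~London Math.~Soc.~(3) {\bf 75} (1997), 308--322.

\bibitem{cm}
Collins, D.J. and Miller, C.F., III,
{\em The word problem in groups of cohomological dimension 2},
in: Groups St.~Andrews 1997 in Bath, I, 211--218, Cambridge Univ.~Press, 1999.

\bibitem{geo}
Geoghegan, R.,
Topological Methods in Group Theory,
Graduate Texts in Mathematics 243, Springer, New York, 2008.

\bibitem{hall}
Hall, P.,
{\em On the finiteness of certain soluble groups},
Proc.~London Math.~Soc.~(3) {\bf 9} (1959), 595--622.

\bibitem{hm}
Hermiller, S. and Mart\'inez-P\'erez, C.,
{\em HNN extensions and stackable groups},
Groups Geom.~Dyn.~{\bf 12} (2018), 1123--1158.

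\bibitem{kh}
Kharlampovich, O.,
{\em A finitely presented solvable group with unsolvable word problem},
Izv.~Akad.~Nauk SSSR Ser.~Mat.~{\bf 45} (1981), 852--873.

\bibitem{kms}
Kharlampovich, O., Myasnikov, A., and Sapir, M.,
{\em Algorithmically complex residually finite groups},
Bull.~Math.~Sci.~{\bf 7} (2017), 309--352.

\bibitem{krop}
Kropholler, P.H.,
{\em On groups of type $(\FP)_\infty$},
J.~Pure Appl.~Algebra {\bf 90} (1993), 55--67.

\bibitem{km}
Kropholler, P.H. and Mullaney, J.,
{\em Cohomological finiteness conditions for a class of metabelian groups},
arXiv:1208.1083.

\bibitem{minsky}
Minsky, M.L.,
{\em Recursive unsolvability of Post's problem of ``tag'' and other topics in theory of Turing machines},
Ann.~of Math.~(2) {\bf 74} (1961), 437--455.

\bibitem{oai}
OpenAI,
{\em A universal group of type $\FF_\infty$},
preprint, 2026, github.com/openai/math.

\end{thebibliography}

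\end{document}
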